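\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\gO}{\varOmega}
\newcommand{\bO}{\overline{\varOmega}}
\newcommand{\pl}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Metastability with several wells]{Metastability for quasilinear parabolic equations with several wells:\\ sharp rates and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $u_t=\ep\tr[a(x,u)D^2u]+b(x)\cdot Du$ when the drift has several stable equilibria. We show that the values of $u$ at these points obey a finite system of ordinary differential equations, and we identify it, prefactors included. Each rate is a transition rate of a linear diffusion times a nonlinear factor determined by a layer at a saddle. We also show that every polynomial vector field with a trapping ball is, for all times, the metastable dynamics of a scalar Dirichlet problem of this type in $\R^3$. In particular, $u^\ep(x,\exp(\lambda/\ep))$ may fail to converge for every large $\lambda$.
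\end{abstract}

\maketitle

\subsection*{Notation}
$\bbS^n(\theta)$ is the set of symmetric $n\times n$ matrices with eigenvalues in $[\theta,\theta^{-1}]$, and $B_r(x)$ is an open ball. The positive constants $C$ and $\kappa$ may vary, but do not depend on $\ep$. A quantity is \emph{exponentially small} if it is $O(\e^{-\kappa/\ep})$. We write $X\preceq Y$ if $X\le \e^{o(1)/\ep}Y$ as $\ep\to0$, uniformly in the solution, the point, the time and the level $c$ under consideration. It suffices to prove such an estimate along a subsequence of an arbitrary sequence of these data, and we do so without relabeling. The parameter $\ep$ is always small.

\section{Introduction}

This paper concerns the behavior, for small $\ep$ and exponentially large times, of bounded solutions of
\begin{equation}\label{pde}
u_t=\ep\tr[a(x,u)D^2u]+b(x)\cdot Du .
\end{equation}
Near a stable equilibrium of $b$, which we call a \emph{well}, a solution soon becomes almost constant in space. This constant then moves very slowly.

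For one well and Dirichlet data, Freidlin and Koralov \cite{FK1} found the limit of $u(x,\exp(\lambda/\ep))$ by large deviations, and Ishii and Souganidis \cite{IS1,IS2} obtained it by comparison arguments. Several wells were treated by Freidlin and Koralov \cite{FK2} and by Koralov and Tcheuko \cite{KT}, under genericity assumptions on the quasi-potentials. These results see only the exponential order of the transition rates. For linear equations with a Gibbs invariant measure, Landim, Lee and Seo \cite{LLS} gave a sharp description of all time scales by Markov chains. We know of no published counterpart for \eqref{pde}.

We address two questions. What is the exact law of motion of the values in the wells? Do the metastable limits exist without genericity? Theorems~\ref{thm:law} and~\ref{thm:ode} concern the first. Theorem~\ref{thm:univ} answers the second negatively.

\smallskip
Let $\gO\subset\R^n$ be a smooth bounded domain. We assume that
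\begin{equation}\label{A1}
\begin{gathered}
a\in C^\infty(\R^n\times\R;\bbS^n(\theta_0)),\qquad b\in C^\infty(\R^n;\R^n),\\
b\text{ points strictly into $\gO$ on }\pl\gO,
\end{gathered}
\end{equation}
and, with $\cE$ the set of zeros of $b$ in $\gO$, that
\begin{equation}\label{A2}
\begin{gathered}
\text{all points of $\cE$ are hyperbolic, and}\\
b\cdot D\Lambda_0<0\ \text{ on }\bO\setminus\cE\ \text{ for some }\Lambda_0\in C^\infty(\bO).
\end{gathered}
\end{equation}
The wells are $x_1,\dots,x_N$, where $N\ge2$, and $A_j\subset\gO$ is the basin of $x_j$. A \emph{saddle} is a point of $\cE$ with a one-dimensional unstable manifold. The remaining equilibria form the set $\cE_2$. Two orbits leave each saddle, and we call them \emph{branches}. We assume that
\begin{equation}\label{A3}
\text{every branch $e$ runs from its saddle $z_e$ to a well $x_{j(e)}$.}
\end{equation}
Conditions \eqref{A2} and \eqref{A3} hold for every Morse--Smale field without periodic orbits. We refer to all the hypotheses together as
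\begin{equation}\label{A}
\text{\eqref{A1}, \eqref{A2} and \eqref{A3}.}
\end{equation}

We fix $C_0>0$ and a neighborhood $\gO'$ of $\bO$, and put $I:=[-C_0-1,C_0+1]$. A \emph{solution} is a classical solution of \eqref{pde} in $\gO'\times(0,\infty)$ with $|u|\le C_0$. No initial or boundary condition is imposed.

For $c\in I$ the frozen operator and its action are
\[
L^c:=\ep\tr[a(x,c)D^2]+b\cdot D,\qquad
S^c(\gamma):=\frac14\int a(\gamma,c)^{-1}(\dot\gamma-b(\gamma))\cdot(\dot\gamma-b(\gamma))\,dt.
\]
The quasi-potential $V^c(x,y)$ is the infimum of $S^c$ over the curves in $\bO$ from $x$ to $y$. We set
\[
V_{ij}(c):=V^c(x_i,x_j),\quad M:=\min_{i,\,c}V^c(x_i,\pl\gO),\quad
v_0:=\min\{M,\min_{i\ne j,\,c}V_{ij}(c)\}>0 .
\]
We fix small open ellipsoids $O_j\ni x_j$ with $\overline O_j\subset A_j$, into which $b$ points strictly. We require that, for all $c\in I$, each point of $\overline O_j$ is reached from $x_j$ within $\overline O_j$ with action at most $v_0/4$. A branch $e$ meets $\pl O_{j(e)}$ at one point $p_e$. Since $\gO$ is connected, every well is the end of a branch. We may thus partition each $\pl O_j$ into Borel sets $\Gamma_e$, $j(e)=j$, such that $\Gamma_e$ is a neighborhood of $p_e$.

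The law of motion has two ingredients. The first is linear. Let $\gO_i$ be the component of $\gO\setminus\bigcup_{j\ne i}\overline O_j$ which contains $x_i$. Let $X$ be the diffusion with generator $L^c$ started at $x_i$, and $\mathsf t$ its exit time from $\gO_i$. For $j(e)\neq i$ the transition rate along $e$ is
\begin{equation}\label{rate}
k_{ie}(c):=\mathbb P(X_{\mathsf t}\in\Gamma_e)\big/\,\mathbb E\,\mathsf t .
\end{equation}

The second ingredient is nonlinear and does not depend on $\ep$. Let $\ell$ be a normal vector to the stable manifold of $z_e$ at $z_e$, and let $\alpha(c)$ be any positive multiple of $a(z_e,c)\ell\cdot\ell$. The \emph{profile} of $(c,c')\in I^2$ is the unique solution of
\begin{equation}\label{profile}
\alpha(c+(c'-c)w)\,w''+\xi w'=0\ \text{ in }\R,\qquad w(-\infty)=0,\quad w(\infty)=1 .
\end{equation}
With $w_0$ the centered normal distribution function of variance $\alpha(c)$, we set
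\begin{equation}\label{Psi}
\Psi_e(c,c'):=\lim_{\xi\to-\infty}w'(\xi)/w_0'(\xi).
\end{equation}
This number does not depend on the multiple chosen. It is positive and continuous, and $\Psi_e(c,c)=1$, but in general $\Psi_e\not\equiv1$; see Appendix~\ref{app}. For $\bc=(c_1,\dots,c_N)\in I^N$ the \emph{flux} along $e$ is
\begin{equation}\label{flux}
F_{ie}(\bc):=k_{ie}(c_i)\,\Psi_e(c_i,c_{j(e)})\,(c_{j(e)}-c_i).
\end{equation}
Sums over $e$ run over the branches with $j(e)\ne i$.

The error term involves only indirect transitions and the exit from $\gO$. For $i\neq j$ let
\begin{gather*}
W_{ij}(c):=\inf\Big\{V^c(x_i,y)+V^c(y,x_j):\ y\in\cE_2\cup\bigcup_{l\ne i,j}\overline O_l\Big\}\in[V_{ij}(c),\infty],\\
\cR_i(\bc):=\sum_{j\ne i}\e^{-W_{ij}(c_i)/\ep}|c_j-c_i|+\e^{-M/\ep}.
\end{gather*}

\begin{thm}\label{thm:law}
Assume \eqref{A}. There is $\tau=\tau(\ep)\ge1$, with $\ep\log\tau\to0$, such that the averages
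\[
c_i(t):=\frac1\tau\int_t^{t+\tau}u(x_i,s)\,ds
\]
have the following properties, uniformly over all solutions and all $t\ge\ep^{-3}$.

\noindent{\rm(i)} On compact subsets of $A_i$, $u(\cdot,t)-c_i(t)$ is exponentially small.

\noindent{\rm(ii)} For each $\delta>0$ there is $\ep_0>0$ such that, if $\ep<\ep_0$, then
\begin{equation}\label{law}
\Big|\dot c_i-\sum_eF_{ie}(\bc)\Big|\le\delta\sum_e|F_{ie}(\bc)|+\e^{\delta/\ep}\cR_i(\bc).
\end{equation}
\end{thm}

The main error in \eqref{law} is relative to the current fluxes, and not to the largest rate. It therefore shrinks when a group of wells equilibrates and a slower transition takes over. The indirect transitions can be eliminated if optimal paths avoid $\cE_2$, that is, if
\begin{equation}\label{H}
V^c(x_i,y)+V^c(y,x_j)>V_{ij}(c)\quad\text{for all }y\in\cE_2,\ c\in I\text{ and }i\ne j.
\end{equation}
This condition allows arbitrary ties among the $V_{ij}$ and arbitrary changes in the hierarchy of cycles.

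\begin{thm}\label{thm:ode}
Assume \eqref{A} and \eqref{H}. For each $\delta\in(0,1)$ there is $\ep_0>0$ with the following property. Let $\ep<\ep_0$ and $t_0\ge\ep^{-3}$, let $u$ be a solution, and let $\bc^\pm:[t_0,t_1]\to I^N$ solve
\begin{equation}\label{ode}
\dot c_i^{\pm}=\sum_e\big(F_{ie}(\bc^\pm)\pm\delta|F_{ie}(\bc^\pm)|\big)\pm\e^{-(M-\delta)/\ep},\qquad c_i^\pm(t_0)=u(x_i,t_0)\pm\ep^2 .
\end{equation}
Then $c_i^--\ep^2\le u(x_i,\cdot)\le c_i^++\ep^2$ on $[t_0,t_1]$ for all $i$.
\end{thm}

There is no restriction on $t_1$. The last term in \eqref{ode} stands for the unknown values of $u$ on $\pl\gO$. For the Cauchy problem with $b(x)\cdot x\le-|x|$ near infinity, $M$ is as large as we wish, and all exponential time scales are covered.

We do not evaluate the linear rates \eqref{rate}. For this reason we need no reversibility, no smoothness of the quasi-potential and no uniqueness of optimal paths. Any linear Eyring--Kramers formula can be inserted in \eqref{flux}; see \cite{BEGK,LS} for the Gibbsian case and \cite{BR,NG} beyond it. For example, consider $u_t=\ep\alpha(u)\Delta u-DU\cdot Du$ with $U$ a confining double-well potential. If $z$ is the saddle and $-\lambda_z$ the negative eigenvalue of $D^2U(z)$, the system is
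\[
\dot c_i=\frac{\lambda_z}{2\pi}\sqrt{\frac{\det D^2U(x_i)}{|\det D^2U(z)|}}\,
\exp\Big(-\frac{U(z)-U(x_i)}{\ep\,\alpha(c_i)}\Big)\Psi(c_i,c_j)(c_j-c_i),\qquad\{i,j\}=\{1,2\}.
\]

For a linear equation the reduced system is that of a finite Markov chain, and it relaxes to equilibrium. In the quasilinear case it can do almost anything.

\begin{thm}\label{thm:univ}
Let $f$ be a polynomial vector field on $\R^d$ which points strictly inward on the boundary of a closed ball $\mathcal B$, and let $p_0$ be an interior point of $\mathcal B$. There exist, independently of $\ep$, a smooth bounded domain $\gO'\subset\R^3$, coefficients $a$ and $b=-DU$ satisfying \eqref{A} in $\gO'$, a smooth function $g$, a number $\lambda_0>0$, some wells $x_1,\dots,x_m$ and a polynomial embedding $\Xi:\mathcal B\to\R^m$ with the following property.

Let $u^\ep$ solve \eqref{pde} in $\gO'\times(0,\infty)$ with $u^\ep=g$ on the parabolic boundary. Then there are $C^1$ curves $p^\ep:[0,\infty)\to\mathcal B$ such that, as $\ep\to0$, $p^\ep(0)\to p_0$ and, uniformly for $s\in[0,\infty)$,
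\[
\dot p^\ep(s)-f(p^\ep(s))\to0\quad\text{and}\quad
\big(u^\ep(x_l,2\pi\e^{\lambda_0/\ep}s)\big)_{l=1}^m-\Xi(p^\ep(s))\to0 .
\]
\end{thm}

The theorem applies, for instance, to the Lorenz system. A limit cycle already destroys the metastable limits.

\begin{cor}\label{cor}
There are data as in Theorem~\ref{thm:univ} such that, for every $\lambda>\lambda_0$, the limit points of $(u^\ep(x_l,\exp(\lambda/\ep)))_{l=1}^m$ as $\ep\to0$ fill a simple closed curve. Moreover, for each small $\ep$, $u^\ep(\cdot,t)$ has no limit as $t\to\infty$.
\end{cor}

These examples are not generic, in agreement with \cite{FK2,KT}. The barriers have equal heights, and the solution is odd. The symmetry is what makes the oscillations persist, since order-preserving flows have no attracting cycles \cite{Hi}. Complicated dynamics in scalar parabolic equations was found by Pol\'a\v cik \cite{Po} for $u_t=\Delta u+f(x,u,Du)$. Here there is no reaction term, the drift is a gradient, and only the small diffusion is nonlinear.

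\smallskip
We describe next the ideas of the proofs. A change of size $\delta$ in $a$ may multiply a rate by $\e^{C/\ep\cdot\delta}$. The uniform asymptotic constancy of \cite{IS2} is therefore too weak for prefactors. Moreover, $u$ is far from constant exactly where the transitions occur.

We first prove that $u$ approaches $c_i$ at the full exponential rate given by the frozen quasi-potential (Proposition~\ref{prop:const}). Then we integrate \eqref{pde} against the Green function of the frozen operator. The linear part produces the rates \eqref{rate}. The rest is quadratic in $u-c_i$, so its integral concentrates at the saddles. There a barrier identifies $u$ with the profile (Proposition~\ref{prop:layer}).

The Green function can have a complicated shape near a saddle \cite{MS}, and we never compute it. Instead we observe that the quadratic term is close to the frozen operator applied to $\Psi_ew_0-w$. By \eqref{Psi} the Gaussian tails cancel in this function. Hence it can be cut off, and Green's formula evaluates the integral.

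For Theorem~\ref{thm:univ} we let only the diffusion along the level sets of $U$ depend on $u$, as in the radial operators of Gilbarg and Serrin \cite{GS}. This keeps the barriers fixed and makes the prefactors arbitrary. We then use two known devices: the embedding of vector fields in neural network equations \cite{FN,Va}, and the doubling which makes a system cooperative \cite{GH}.

\subsection*{Organization of the paper}
Section~\ref{sec:qp} treats the quasi-potentials and the frozen problem. Section~\ref{sec:ac} contains the exponential form of the asymptotic constancy, and Section~\ref{sec:layer} the analysis at a saddle. The three theorems are proved in Sections~\ref{sec:law}, \ref{sec:ode} and~\ref{sec:univ}. Appendix~\ref{app} is devoted to \eqref{profile}. We assume \eqref{A} throughout.

\section{Quasi-potentials and the frozen problem}\label{sec:qp}

We use some standard facts; see \cite{FW,IS1}. The function $V^c(x,y)$ is Lipschitz in $(x,y,c)$, satisfies the triangle inequality, and vanishes if $y$ lies on the forward orbit of $x$. With
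\[
H^c(x,p):=a(x,c)p\cdot p+b(x)\cdot p,
\]
both $\psi=V^c(y,\cdot)$ and $\psi=-V^c(\cdot,y)$ satisfy $H^c(x,D\psi)\le0$ almost everywhere.

If $x$ is attracted to an asymptotically stable compact set and $V^c(x,y)=0$, then $y$ lies in this set or on the forward orbit of $x$. This applies to a well, to the closure of the two branches of a saddle, and to the maximal invariant set in $\gO$. In particular, $V^c(x,y)>0$ in each of the following cases:
\begin{equation}\label{pos}
\begin{gathered}
x=x_j\ne y;\qquad x\in A_j,\ y\notin A_j;\qquad x\in\gO,\ y\in\pl\gO;\\
\text{$x$ is a saddle, and $y$ is a well at which no branch of $x$ ends.}
\end{gathered}
\end{equation}

\subsection*{Smooth strict subsolutions}

\begin{lem}\label{lem:lyap}
There is $\Lambda\in C^\infty(\bO)$ such that
\begin{equation}\label{lyap}
\theta_0^{-1}|D\Lambda|^2+b\cdot D\Lambda\le-\kappa\dist(x,\cE)^2 .
\end{equation}
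Near each $z\in\cE$, $\Lambda-\Lambda(z)$ is a quadratic form in $x-z$. If $z$ is a well, this form is positive definite. Otherwise $\tr[AD^2\Lambda]\le-\kappa$ near $z$ for all $A\in\bbS^n(\theta_0)$.
\end{lem}

\begin{proof}
On the stable and unstable subspaces of $Db(z)$ choose positive definite forms $Q^s$ and $Q^u$ whose derivatives along the linearized flow are negative and positive definite, respectively. Put $Q_z:=Q^s-KQ^u$. For large $K$ it has the required sign properties.

Add to $\Lambda_0$ small multiples of the $Q_z$, cut off near $z$. This gives $\Lambda_1$ with $b\cdot D\Lambda_1\le-\kappa\dist(x,\cE)^2$, and hence $D\Lambda_1=0$ on $\cE$. Now replace $\Lambda_1$ by $(1-\chi)\Lambda_1+\chi(\Lambda_1(z)+Q_z)$. Here $\chi$ is a logarithmic cutoff with small support, equal to $1$ near $z$, with $|x-z||D\chi|\le\eta$. The term containing $b\cdot D\chi$ is $O(\eta|x-z|^2)$, so the inequality persists for small $\eta$. A small multiple of the result satisfies \eqref{lyap}.
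\end{proof}

The next lemma is a variant of the approximation in \cite[Section 2]{IS1}.

\begin{lem}\label{lem:smooth}
Let $G$ be $\gO$ or $\gO_i$, and let $\psi_0$ be Lipschitz with $H^c(x,D\psi_0)\le0$ a.e.\ in $G$. For each $\delta>0$ there are $\eta\in(0,1)$ and $\psi\in C^\infty(\overline G)$ such that $|\psi-\psi_0|<\delta$, $\psi-\eta\Lambda$ is constant near each point of $\cE\cap G$, and $H^c(x,D\psi)<0$ on $\overline G\setminus\cE$.
\end{lem}

\begin{proof}
Compose $\psi_0$ with a nondecreasing $1$-Lipschitz function which is close to the identity and constant near each point of $\psi_0(\cE\cap G)$. Since $H^c$ is convex in $p$ and $H^c(x,0)=0$, the result is a subsolution. Compose it on the right with a map of $\overline G$ into $G$ which is $C^1$-close to the identity, and mollify. We obtain a smooth $\psi_1$ which is constant in fixed neighborhoods of the equilibria, and for which $\max H^c(x,D\psi_1)$ is as small as we please. By convexity and \eqref{lyap}, $\psi:=(1-\eta)\psi_1+\eta\Lambda$ works, provided $\eta$ is chosen before $\psi_1$.
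\end{proof}

\subsection*{The end of an optimal transition}

\begin{lem}\label{lem:K}
Fix $c$, omit it from the notation, and let $i\ne j$ and $V_{ij}<\min\{W_{ij},M\}$. Set
\[
K_j:=\{x\in\bO:\ V(x_i,x)=V_{ij},\ V(x,x_j)=0\}.
\]
Every point of $K_j\setminus\{x_j\}$ lies in the closure of a branch $e$ with $j(e)=j$ and $z_e\in K_j$. For such $e$, the other branch of $z_e$ ends at a well $x_l$ with $V_{il}<V_{ij}$.
\end{lem}

\begin{proof}
Let $x\in K_j$. Tonelli's compactness theorem, applied to minimizing sequences, gives a curve $\gamma:[-1,1]\to\bO$ with $\gamma(0)=x$ and
\[
V(x_i,\gamma(-1))+S(\gamma|_{[-1,0]})=V_{ij},\qquad S(\gamma|_{[0,1]})+V(\gamma(1),x_j)=0 .
\]
It stays in $\gO$, because $V_{ij}<M$, and it minimizes $S$ between its endpoints. Hence it is a smooth solution of the Euler--Lagrange equation. Orbits of $b$ solve the same equation, and $\gamma$ is an orbit on $[0,1]$. By uniqueness it is an orbit on $[-1,1]$, and therefore lies in $K_j$.

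Thus $K_j$ is compact and invariant in both time directions. By \eqref{A2} it consists of equilibria and orbits joining them. It misses $\cE_2$, because $V_{ij}<W_{ij}$, and its only well is $x_j$. The first claim follows from \eqref{A3} and \eqref{pos}.

Almost minimizing curves from $x_i$ to $z_e$ cross every small sphere about $z_e$. So there are points $x\ne z_e$, arbitrarily near $z_e$, with $V(x_i,x)+V(x,z_e)=V_{ij}$. If $V(x,z_e)=0$, then $x\in K_j$, and hence $x\in A_j$, which contradicts \eqref{pos}. Thus $V(x,z_e)>0$, and $x$ is not on the stable manifold of $z_e$. It follows that $x\in A_l$, where $x_l$ is the end of a branch of $z_e$. Then $V_{il}\le V(x_i,x)<V_{ij}$, and in particular $l\ne j$.
\end{proof}

\subsection*{The Green measure}
With $X$ and $\mathsf t$ as in \eqref{rate}, define
\[
\mu(\cdot):=\frac1{\mathbb E\,\mathsf t}\,\mathbb E\int_0^{\mathsf t}\mathbf 1_{\{X_s\in\,\cdot\,\}}\,ds,\qquad
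\nu(\cdot):=\frac{\mathbb P(X_{\mathsf t}\in\cdot\,)}{\mathbb E\,\mathsf t}.
\]
Then $\mu$ is a probability measure on $\gO_i$ and $k_{ie}=\nu(\Gamma_e)$. We write $k_{ij}:=\nu(\pl O_j)$. Green's formula reads
\begin{equation}\label{green}
\int L^c\varphi\,d\mu=\int(\varphi-\varphi(x_i))\,d\nu\qquad\text{for }\varphi\in C^2(\bO_i).
\end{equation}

Let $\tilde V_i^c(x)\ge V^c(x_i,x)$ be the infimum of $S^c$ over the curves in $\bO_i$ from $x_i$ to $x$, and let $\tilde V_{ij}(c):=\min_{\pl O_j}\tilde V_i^c$. If $n=1$ and the wells are not adjacent, then $\tilde V_{ij}=\infty$ and $k_{ij}=0$. A curve from $x_i$ to $x_j$ either meets a third set $\overline O_l$ or reaches $\pl O_j$ within $\bO_i$. Therefore
\begin{equation}\label{tilde}
\min\{\tilde V_{ij},W_{ij}\}\le V_{ij}\le\tilde V_{ij}.
\end{equation}
The following bounds belong to the theory in \cite{FW}. We prove them because we need uniformity in $c$.

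\begin{lem}\label{lem:lin}
We have $\int\e^{\tilde V_i^c/\ep}\,d(\mu+\nu)\preceq1$ and $\e^{-\tilde V_{ij}(c)/\ep}\preceq k_{ij}(c)\preceq\e^{-\tilde V_{ij}(c)/\ep}$.
\end{lem}

\begin{proof}
We may assume that $c\to c_*$. Apply Lemma~\ref{lem:smooth} to $\tilde V_i^{c_*}$ with a small $\delta$, and put $\varphi:=\e^{\psi/\ep}$. Then
\[
L^c\varphi=\varphi\,\big(\ep^{-1}H^c(x,D\psi)+\tr[a(x,c)D^2\psi]\big).
\]
The only well in $\gO_i$ is $x_i$. By Lemma~\ref{lem:lyap}, $L^c\varphi\le-\kappa\varphi$ outside a small ball about $x_i$, and so $L^c\varphi\le-\kappa\varphi+C\e^{2\delta/\ep}$ in $\gO_i$. Since $\varphi\ge2\varphi(x_i)$ on $\pl\gO_i$, \eqref{green} gives $\int\varphi\,d(\mu+\nu)\le C\e^{2\delta/\ep}$. This proves both upper bounds, and shows that $\mu$ concentrates at $x_i$.

There is a curve on some $[0,T]$, with action less than $\tilde V_{ij}(c_*)+\delta$, which starts at $x_i$, stays in $\gO_i\cup\overline O_j$ and ends in $O_j$. By the Markov property,
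\[
Tk_{ij}\ge\int\mathbb P_x(\mathsf t\le T,\ X_{\mathsf t}\in\pl O_j)\,d\mu(x).
\]
The large deviation lower bound for a tube about a curve holds with converging initial points \cite[Theorem 5.6.12]{DZ}, and we may regard $c$ as an additional constant coordinate. Hence $k_{ij}\ge\e^{-(\tilde V_{ij}(c_*)+2\delta)/\ep}$.
\end{proof}

\section{The asymptotic constancy with exponential rates}\label{sec:ac}

We start with a local estimate. Let $\gamma_x$ be the orbit of $b$ from $x$. The \emph{tube} of $(x,t)$ is the set of points $(\gamma_x(s)+\sqrt\ep\,y,\,t-s)$ with $|y|\le1$ and $0\le s\le1$.

\begin{lem}\label{lem:sch}
There is $\beta\in(0,1)$ such that, for all solutions, $x\in\bO$, $t\ge2$ and $c\in\R$, the $C^{2,\beta}(B_{1/2}(0))$ norm of $y\mapsto u(x+\sqrt\ep\,y,t)-c$ is at most $C$ times the supremum of $|u-c|$ over the tube.
\end{lem}

\begin{proof}
In the variables $(y,-s)$ the equation is uniformly parabolic. Its drift $\ep^{-1/2}(b(\gamma_x+\sqrt\ep\,y)-b(\gamma_x))$ is bounded in $C^1$. The Krylov--Safonov estimate \cite{Kr} bounds a H\"older norm of $u$, and hence of $a(\cdot,u)$. Now apply the interior Schauder estimate to the linear equation solved by $u-c$.
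\end{proof}

\subsection*{Oscillation in a well}
The use of the Harnack inequality in doubled variables comes from \cite{IS2}. We combine it with a moving barrier to gain an exponential factor.

\begin{lem}\label{lem:osc}
For each small $r>0$ there are $r',\kappa>0$ such that, for all solutions and $t'\ge t>\ep^{-2}$,
\[
\operatorname*{osc}_{B_{r'}(x_j)\times[t,t']}u\le(1+t'-t)\,\e^{-\kappa/\ep}\operatorname*{osc}_{B_r(x_j)\times[t-\ep^{-2},t']}u .
\]
\end{lem}

\begin{proof}
We regard \eqref{pde} as a linear equation and normalize the last oscillation to be $1$. Let $X=(x,y)$, $X_0=(x_j,x_j)$ and $s_0=t-\ep^{-2}$. The function $v(X,s):=u(x,s)-u(y,s)\le1$ solves a linear equation $v_s=\mathcal Lv$ of the same type, with drift $(b(x),b(y))$, and $v(X_0,\cdot)=0$.

Put $q(X):=\Lambda(x)+\Lambda(y)-2\Lambda(x_j)$ on $B_r(x_j)^2$, and choose $q_0>0$ so that $\{q\le q_0\}$ is compact there. For $\eta\in(0,1)$ set
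\[
Z:=\exp\big(\eta(q-\rho(s))/\ep\big),\qquad\rho(s):=\min\{\ep(s-s_0-3),\,q_0/2\}.
\]
By \eqref{lyap}, $Z_s-\mathcal LZ\ge\eta Z(\kappa|X-X_0|^2/\ep-C)$. This is positive outside $B_{R\sqrt\ep}(X_0)$, with $R$ independent of $\eta$. Also $Z>1$ if $s<s_0+3$ or $q=q_0$. So a first contact point $(X,s)$ of $v$ and $Z$ has $X\in B_{R\sqrt\ep}(X_0)$ and $s\ge s_0+3$.

Let $Z^*$ be the supremum of $Z$ over $B_{2R\sqrt\ep}(X_0)\times[s-2,s]$, so that $Z^*\le\e^{C\eta}Z(X,s)$. In this cylinder $Z^*-v$ is a nonnegative solution, and it equals $Z^*$ at $(X_0,s-1)$. The Harnack inequality \cite{Kr}, after scaling by $\sqrt\ep$, gives $v(X,s)\le(1-\kappa)Z^*$, with $\kappa$ independent of $\eta$. For small $\eta$ this contradicts the contact. Hence $v\le Z$, and
\[
|u(x,s)-u(x_j,s)|\le h:=\e^{-\eta q_0/4\ep}\quad\text{on }\overline{B}_{r'}(x_j)\times[t,t'].
\]

For large $C$, the function $u(x_j,t)+2h+2h|x-x_j|^2/r'^2+Ch(s-t)$ is a strict supersolution. By the last display, $u$ cannot first touch it on $\pl B_{r'}(x_j)$. So it bounds $u$ from above. The lower bound is symmetric.
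\end{proof}

\subsection*{A barrier which freezes the coefficients}
The barrier below has the full slope of the frozen quasi-potential only where it is small. At a contact point in that region, the solution is automatically close to the frozen level.

\begin{lem}\label{lem:one}
Fix $r>0$. Let $u$ be a solution, $c\in I$, $t>\ep^{-2}$, and let $v$ be $u-c$ or $c-u$. If $M_j\ge0$ and $v\le M_j$ on $B_r(x_j)\times[t-\ep^{-2},t]$ for all $j$, then
\[
v(x,t)\preceq\sum_jM_j\,\e^{-V^c(x,x_j)/\ep}+\e^{-V^c(x,\pl\gO)/\ep}\quad\text{on }\bO.
\]
\end{lem}

\begin{proof}
We may assume that the $M_j$ are bounded, $c\to c_*$ and $-\ep\log M_j\to\beta_j\in[0,\infty]$. With $V=V^{c_*}$, let
\begin{equation}\label{phi}
\phi(x):=\min\big\{\min_j(\beta_j+V(x,x_j)),\ V(x,\pl\gO)\big\}.
\end{equation}
Fix a small $\delta>0$ and apply Lemma~\ref{lem:smooth} to $-\phi$. We call the result $-\varphi$. Choose a smooth convex $\Theta$ with $\Theta(y)=\theta_0^2y$ for $y\le\delta$ and $\Theta'(y)=1$ for $y\ge2\delta$. Set
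\[
Z(x,s):=\exp\big(-\Theta(\varphi(x)-\rho(s))/\ep\big).
\]
Here $\rho$ equals $\max\varphi+1$ at time $t-\ep^{-2}$, decreases with speed $\kappa'\ep$ until it reaches $3\delta$, and is constant afterwards. For any fixed $\kappa'>0$ we have $\rho(t)=3\delta$.

At the initial time and on $\pl\gO$, $Z$ is exponentially large. In a small fixed ball about $x_j$ we have $\varphi-\rho\le\beta_j-\delta$, and hence $Z>M_j$. So a first contact point of $v$ and $Z$ lies in $\gO$, outside these balls. At such a point, with $A=a(x,u)$, the convexity of $\Theta$ gives
\begin{equation}\label{contact}
0\le\ep^{-1}\big(\Theta'AD\varphi\cdot D\varphi-b\cdot D\varphi\big)-\tr[AD^2\varphi]+\kappa' .
\end{equation}

Near an equilibrium which is not a well, $\varphi+\eta\Lambda$ is constant. There \eqref{contact} contradicts Lemma~\ref{lem:lyap}, if $\kappa'$ is small. Elsewhere $H^{c_*}(x,-D\varphi)\le-\kappa$, and there are two cases. If $\varphi-\rho\le\delta$, then $\Theta'A=\theta_0^2A\le a(x,c_*)$. If not, then $|u-c|=Z$ is exponentially small, and $\Theta'A\le a(x,c_*)+o(1)$. In both cases \eqref{contact} fails.

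Thus $v\le Z$. Since $\Theta(y)\ge y-2\delta$, we obtain $v(\cdot,t)\le\e^{-(\phi-6\delta)/\ep}$.
\end{proof}

\begin{prop}\label{prop:const}
Let $0\le\tau\preceq1$, let $u$ be a solution and $t\ge\ep^{-3}$. For each $j$, let $c_j$ be a value taken by $u(x_j,\cdot)$ on $[t,t+\tau]$. Then, for all $c\in I$,
\[
|u(x,s)-c|\preceq\sum_j|c_j-c|\,\e^{-V^c(x,x_j)/\ep}+\e^{-V^c(x,\pl\gO)/\ep}\quad\text{on }\bO\times[t-2\ep^{-2},t+\tau].
\]
In particular, at these times $u-c_j$ is exponentially small on compact subsets of $A_j$.
\end{prop}

\begin{proof}
We may assume that $c\to c_*$ and $-\ep\log|c_j-c|\to\beta_j$. Define $\phi$ by \eqref{phi}. For $K\in\mathbb N$ put $J_K:=[t-K\ep^{-2},t+\tau]$ and
\[
\beta_j^K:=\sup_{r>0}\ \liminf_{\ep\to0}\Big(-\ep\log\sup_{B_r(x_j)\times J_K}|u-c|\Big),\qquad\beta_j^*:=\inf_K\beta_j^K .
\]
Let $\phi^K$ be given by \eqref{phi} with $\beta_j^K$ in place of $\beta_j$. By Lemma~\ref{lem:one}, $|u-c|\preceq\e^{-\phi^{K+1}/\ep}$ on $\bO\times J_K$. So it suffices to show that $\beta_j^*\ge\phi(x_j)$ for all $j$.

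Lemma~\ref{lem:osc} gives $\beta_j^K\ge\min\{\beta_j,\ \kappa(r)+\inf_{B_r(x_j)}\phi^{K+2}\}$. Letting $K\to\infty$, we find
\[
\beta_j^*\ge\min\Big\{\beta_j,\ \ \kappa(r)+\beta_j^*,\ \ \min_{l\ne j}(\beta_l^*+V_{jl})-Cr,\ \ V(x_j,\pl\gO)-Cr\Big\}.
\]
Suppose that $\beta_j^*<\phi(x_j)$, and choose such a $j$ with the least $\beta_j^*$. Then $\beta_j^*<\beta_j$ and $\beta_j^*<V(x_j,\pl\gO)$. Letting $r\to0$, we get $\beta_j^*\ge\beta_l^*+V_{jl}$ for some $l\ne j$. As $V_{jl}>0$, the choice of $j$ gives $\beta_l^*\ge\phi(x_l)$. Hence $\beta_j^*\ge V_{jl}+\phi(x_l)\ge\phi(x_j)$, a contradiction.

The last assertion follows from \eqref{pos} on taking $c=c_j$.
\end{proof}

\section{Barrier functions at a saddle}\label{sec:layer}

Fix a branch $e$ from $z$ to $x_j$, and let the other branch of $z$ end at $x_l$. Let $\lambda>0$ be the unstable eigenvalue of $Db(z)$. We straighten the stable and unstable manifolds. This gives smooth coordinates $(y,x')\in\R\times\R^{n-1}$, centered at $z$, with $y>0$ on $e$ and
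\[
b\cdot Dy=(\lambda+O(|x-z|))\,y,\qquad b\cdot D|x'|^2\le0 .
\]
Near $z$ we have $\{y>0\}\subset A_j$ and $\{y<0\}\subset A_l$. We set
\[
\ell:=Dy(z),\qquad\alpha(c):=\lambda^{-1}a(z,c)\ell\cdot\ell,\qquad\xi:=y/\sqrt\ep .
\]

\begin{prop}\label{prop:layer}
Consider a sequence of data as in Proposition~\ref{prop:const}. Assume that $c\to c_*$, that $c_l-c$ is exponentially small, and that $d:=c_j-c$ satisfies $d\to d_*$ and $\ep\log|d|\to0$. Let $v:=(u-c)/d$ and $\alpha_*:=\alpha(c_*)$, and let $w$ be the profile of $(c_*,c_*+d_*)$. The following hold uniformly at times in $[t,t+\tau]$.

\noindent{\rm(i)} If $x\to z$ and $\xi(x)$ stays bounded, then $v-w(\xi)\to0$ and $\ep D^2v-w''(\xi)\,\ell\otimes\ell\to0$.

\noindent{\rm(ii)} For some $\kappa_1>0$ and in a fixed neighborhood of $z$,
\[
|v|\,|\ep D^2v|\le CG(\xi),\qquad
G(\xi):=\begin{cases}\exp(-3\xi^2/4\alpha_*)&\text{if }\xi\le0,\\ \exp(-\kappa_1\xi^2)&\text{if }\xi\ge0.\end{cases}
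\]
\end{prop}

\begin{proof}
Fix $\eta\in(0,1/2)$. We work in the box $\{|x'|\le r,\ |y|\le r'\}$, where $r$ is small and $2r'=\eta(r/2)^3$, and at times $s\in[s_0,t+\tau]$, where $s_0=t-\ep^{-2}$.

Apply Lemma~\ref{lem:one} at the levels $\max\{c,c_j\}$ and $\min\{c,c_j\}$. By Proposition~\ref{prop:const} we may take $M_j$ and $M_l$ exponentially small. By \eqref{pos} the other terms are exponentially small in the box. Hence, with $h=\e^{-\kappa/\ep}$ and $\kappa$ small,
\begin{equation}\label{box}
\begin{gathered}
-h\le v\le1+h\ \text{ in the box},\\
|v|\le h\ \text{ if }y=-r',\qquad|v-1|\le h\ \text{ if }y=r'.
\end{gathered}
\end{equation}

Let $w^\pm$ be the profile of $(c\pm2hd,\,c_j\pm2hd)$, and define
\begin{gather*}
\rho:=\sqrt{y^2+R^2\ep}+(|x'|-r/2)_+^3+\e^{-\lambda(s-s_0)/8},\\
v^\pm:=w^\pm\big((y\pm\eta\rho)/\sqrt\ep\big)\pm2h .
\end{gather*}
We claim that $v^-<v<v^+$ for suitable $R$ and $r$. The two bounds are symmetric, and we prove the upper one.

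Put $Y:=y+\eta\rho$. On the face $y=-r'$ we have $v^+>2h>v$. On the rest of the parabolic boundary $Y\ge r'$, so $v^+>1+h$ if $\kappa$ is small. At a first interior contact point, $u=c+dv^+$. We use \eqref{profile} and divide by $(w^+)'/\sqrt\ep>0$ to get
\begin{equation}\label{contact2}
Y_s+\frac{a(x,u)DY\cdot DY}{\alpha(u)}\,Y-\ep\tr[a(x,u)D^2Y]-b\cdot DY\le0 .
\end{equation}
Let $p:=y/\sqrt{y^2+R^2\ep}$. The quotient in \eqref{contact2} equals $\lambda(1+\eta p)^2+O(r)$. Since $\rho\ge\max\{|y|,R\sqrt\ep\}$, we also have
\begin{gather*}
Y_s\ge-\lambda\eta\rho/8,\qquad b\cdot DY\le\lambda(1+\eta p)y+Cr\rho,\\
\ep|D^2Y|\le C\ep+C\eta\sqrt\ep/R\le C(\sqrt\ep+\eta R^{-2})\rho .
\end{gather*}
Moreover, $py\ge0$, and so
\[
(1+\eta p)^2Y-(1+\eta p)y=\eta(1+\eta p)py+\eta(1+\eta p)^2\rho\ge\eta\rho/4 .
\]
The left side of \eqref{contact2} is therefore at least $\rho\,(\lambda\eta/8-Cr-C\eta R^{-2}-C\sqrt\ep)$. This is positive if $R$ is large and $r$ is small compared with $\eta$. The claim follows.

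Consequently, in a neighborhood of $z$ which depends on $\eta$, and for $s\ge t-1$,
\begin{equation}\label{sandwich}
w^-\big(\xi-\eta(|\xi|+R+1)\big)-2h\le v\le w^+\big(\xi+\eta(|\xi|+R+1)\big)+2h .
\end{equation}
Here $R$ does not depend on $\eta$, and $w^\pm\to w$ by Lemma~\ref{lem:prof}. Letting $\eta\to0$ gives the first limit in (i). The second follows by interpolation with the $C^{2,\beta}$ bound of Lemma~\ref{lem:sch}.

For (ii), take $\eta=1/10$ and shrink the neighborhood so that $h\le\e^{-\xi^2/\alpha_*}$ there. By \eqref{sandwich} and Lemma~\ref{lem:prof}, $|v|\le C\e^{-2\xi^2/5\alpha_*}$ for $\xi\le0$, and $|v-1|\le C\e^{-\kappa\xi^2}$ for $\xi\ge0$. Along forward orbits $y$ keeps its sign and $|y|$ increases. Hence Lemma~\ref{lem:sch} bounds $|\ep D^2v|$ by $C\e^{-3\xi^2/8\alpha_*}$ for $\xi\le0$, and by $C\e^{-\kappa_1\xi^2}$ for $\xi\ge0$.
\end{proof}

\section{The proof of Theorem~\ref{thm:law}}\label{sec:law}

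Part (i) is contained in Proposition~\ref{prop:const}. For later use we prove (ii) in a slightly stronger form:
\begin{equation}\label{strong}
\begin{gathered}
\text{\eqref{law} remains true if, in \eqref{flux}, $k_{ie}(c_i)$ is replaced}\\
\text{by $k_{ie}(c)$, for any $c$ with }|c-c_i(t)|\le\e^{-v_0/3\ep}.
\end{gathered}
\end{equation}
We fix $i$ and write $u_j(s):=u(x_j,s)$. The operator $L$, the measures $\mu$ and $\nu$ and the rates are taken at the level $c$.

\smallskip
\emph{Step 1. The choice of $\tau$.} Apply Proposition~\ref{prop:const} with $\tau=0$, at time $s$ and level $u_i(s)$, and integrate against $\mu$. We use Lemma~\ref{lem:lin}, the triangle inequality and \eqref{tilde}. This gives $\tau_0(\ep)$, with $1\le\tau_0\preceq1$, such that, whenever $|c-u_i(s)|\le\ep$,
\begin{equation}\label{edge}
\Big|\int u(\cdot,s)\,d\mu-u_i(s)\Big|\le\tau_0\Big(\sum_{j\ne i}\big(k_{ij}+\e^{-W_{ij}(c)/\ep}\big)|u_j(s)-u_i(s)|+\e^{-M/\ep}\Big).
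\end{equation}
We set $\tau:=\tau_0/\ep$ and note that $\dot c_i(t)=(u_i(t+\tau)-u_i(t))/\tau$.

\smallskip
\emph{Step 2. The exponents.} Suppose that \eqref{strong} fails for some $\delta$ along a sequence with $\ep\to0$. Write $c_j=c_j(t)$ and $d_j:=c_j-c_i$. We may assume that $c_i\to c_*$, that the $d_j$ converge, and that $-\ep\log|d_j|\to\beta_j\in[0,\infty]$. In particular $\beta_i=\infty$. From now on $V$ and $W$ are taken at the level $c_*$, $\phi$ is given by \eqref{phi}, and all estimates are uniform for $s\in[t,t+\tau]$.

The function $\phi$ is nondecreasing along orbits. So Proposition~\ref{prop:const} and Lemma~\ref{lem:sch} give
\begin{equation}\label{crude}
|u-c_i|+|\ep D^2u|\preceq\e^{-\phi/\ep}.
\end{equation}
Put $\sigma:=\phi(x_i)$. Then $V(x_i,\cdot)+\phi\ge\sigma$. Both $|\dot c_i|$ and the absolute values of the fluxes are $\preceq\e^{-\sigma/\ep}$. Since \eqref{strong} fails, $\cR_i$ must be of smaller exponential order, that is,
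\begin{equation}\label{gap}
M>\sigma\quad\text{and}\quad W_{ij}+\beta_j>\sigma\ \text{ for all }j\ne i.
\end{equation}
Thus $\sigma=V_{ij}+\beta_j$ for some $j$. Every such $j$ satisfies the hypothesis of Lemma~\ref{lem:K}, and $\tilde V_{ij}=V_{ij}$ by \eqref{tilde}. By Lemma~\ref{lem:lin},
\[
\Sigma:=\sum_{j\ne i}k_{ij}|d_j|=\e^{-(\sigma+o(1))/\ep}.
\]
We call a quantity \emph{negligible} if it is $O(\e^{-(\sigma+\kappa)/\ep})$ for some $\kappa>0$. It is then $o(\Sigma)$. Since $\Psi_e\ge\kappa$, we reach a contradiction once we show that
\begin{equation}\label{goal}
\dot c_i=\sum_ek_{ie}\Psi_e(c_i,c_{j(e)})\,d_{j(e)}+o(\Sigma).
\end{equation}

\smallskip
\emph{Step 3. The linear part.} We claim that, for $j\ne i$ and uniformly for $x\in\overline O_j$,
\begin{equation}\label{wells}
\e^{-V(x_i,x)/\ep}\,|u(x,s)-u_i(s)-d_j|\quad\text{is negligible.}
\end{equation}
Note that $V(x_i,x)\ge V_{ij}>0$. The contribution of $u_i(s)-c_i$ is therefore negligible by \eqref{crude}, and it remains to treat $u(x,s)-c_j$. This difference is exponentially small, which suffices if $\beta_j=0$, since then $V_{ij}\ge\sigma$. If $\beta_j>0$, then $c_j\to c_*$, and Proposition~\ref{prop:const} at the level $c_j$ gives
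\[
|u(x,s)-c_j|\preceq\sum_{l\ne j}(|d_j|+|d_l|)\,\e^{-V(x,x_l)/\ep}+\e^{-V(x,\pl\gO)/\ep}.
\]
After multiplication by $\e^{-V(x_i,x)/\ep}$, the three kinds of terms have exponents at least $V_{ij}+\beta_j+\kappa$, $W_{il}+\beta_l$ and $M$. So \eqref{wells} follows from \eqref{gap}.

By \eqref{wells} at $x=x_j$ and \eqref{gap}, the right side of \eqref{edge} is $O(\tau_0\Sigma)$. Hence
\[
\dot c_i=\frac1\tau\int_t^{t+\tau}\!\!\int u_t(\cdot,s)\,d\mu\,ds+o(\Sigma).
\]
Define
\[
E:=\tr\big[(a(x,u)-a(x,c_i))\,\ep D^2u\big].
\]
Then $|u_t-Lu-E|\le C|c-c_i||\ep D^2u|$, and the $\mu$-integral of this is negligible by \eqref{crude} and Lemma~\ref{lem:lin}. By \eqref{green}, \eqref{wells}, Lemma~\ref{lem:lin} and $M>\sigma$,
\[
\int Lu\,d\mu=\int(u-u_i(s))\,d\nu=\sum_ek_{ie}d_{j(e)}+o(\Sigma).
\]
Thus \eqref{goal} reduces to
\begin{equation}\label{goal2}
\int E\,d\mu=\sum_ek_{ie}\big(\Psi_e(c_i,c_{j(e)})-1\big)d_{j(e)}+o(\Sigma).
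\end{equation}

\smallskip
\emph{Step 4. Localization.} Call a branch $e$ \emph{active} if $\beta_{j(e)}=0$ and $V(x_i,z_e)=\sigma$.

Let $e$ be inactive and $j=j(e)\ne i$. If $\beta_j>0$, then $\Psi_e(c_i,c_j)\to1$. If $\beta_j=0$, then $V(x_i,\cdot)\ge V_{ij}\ge\sigma$ on $\overline\Gamma_e$. By Lemma~\ref{lem:K}, the value $\sigma$ could be attained only at $p_e$, and only if $e$ were active. So $k_{ie}$ is negligible. In both cases $e$ contributes $o(\Sigma)$ to the sum in \eqref{goal2}.

By \eqref{crude}, $|E|\preceq\e^{-2\phi/\ep}$. Near a point of a basin, $\ep D^2u$ is exponentially small, so that $|E|\preceq\e^{-(\phi+\kappa)/\ep}$ there. By Lemma~\ref{lem:lin}, a point $x\in\bO_i$ thus has a neighborhood over which the integral of $|E|$ is negligible, unless
\[
\phi(x)=0,\qquad V(x_i,x)=\sigma,\qquad x\notin A_1\cup\dots\cup A_N .
\]
Such an $x$ lies in $\gO$, and so $\beta_j=V(x,x_j)=0$ for some $j$. Then $V_{ij}=\sigma$ and $x\in K_j$. By Lemma~\ref{lem:K}, $x=z_e$ for an active $e$.

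If $e$ is active, the other branch of $z_e$ ends at a well $x_l$ with $V_{il}<\sigma$. Hence $\beta_l>0$, and that branch is not active. It now suffices to show, for an active $e$ from $z$ to $x_j$ and a small neighborhood $\mathcal N$ of $z$, that
\begin{equation}\label{goal3}
\int_{\mathcal N}\frac E{d_j}\,d\mu=(\Psi-1)k_{ie}+o(k_{ij}),\qquad\Psi:=\lim\Psi_e(c_i,c_j).
\end{equation}
Here $k_{ij}=\e^{-(\sigma+o(1))/\ep}$. Proposition~\ref{prop:layer} applies at the level $c_i$, and we use its notation.

\smallskip
\emph{Step 5. A flux identity.} Let $f\in C^2(\R)$ satisfy
\begin{equation}\label{adm}
\begin{aligned}
|f|+|f'|+|f''|&\le C\e^{-5\xi^2/8\alpha_*}&&\text{for }\xi\le0,\\
|f-f(\infty)|+|f'|+|f''|&\le C\e^{-\kappa\xi^2}&&\text{for }\xi\ge0 .
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{identity}
\int_{\mathcal N}L[f(\xi)]\,d\mu=f(\infty)\,k_{ie}+o(k_{ij}).
\end{equation}

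Consider the field $b-2\alpha_*^{-1}y\,a(x,c_*)Dy$. It equals $b$ on $\{y=0\}$, and along it $\dot y=(-\lambda+O(|x-z|))y$. So its orbits near $z$ tend to $z$. The orbit from $x$ has action $(1+O(|x-z|))\,y(x)^2/2\alpha_*$. Therefore $V(x,x_j)\le9y^2/16\alpha_*$ near $z$.

Let $\mathcal C$ be the closed arc of $e$ from $z$ to $p_e$. Extend $y$ smoothly to a thin neighborhood of $\mathcal C$, keeping it positive near $\mathcal C\setminus\{z\}$. In this neighborhood
\begin{equation}\label{strict}
V(x_i,x)+5\min\{y,0\}^2/8\alpha_*>\sigma\quad\text{for }x\in\bO_i\setminus\mathcal C.
\end{equation}
For $y<0$ this follows from $V(x_i,x)+V(x,x_j)\ge\sigma$ and the preceding bound. For $y\ge0$ we have $V(x,x_j)=0$, and it follows from Lemma~\ref{lem:K}.

Choose a cutoff $\chi$ supported in this neighborhood and equal to $1$ near $\mathcal C\cup\overline{\mathcal N}$. Apply \eqref{green} to $\chi f(\xi)$. By \eqref{adm}, \eqref{strict} and Lemma~\ref{lem:lin}, any compact set disjoint from $\mathcal C$ contributes a negligible amount to the left side. Near a point of $\mathcal C\setminus\{z\}$, the integrand is exponentially small and $V(x_i,\cdot)\ge\sigma$. So the complement of $\mathcal N$ contributes a negligible amount.

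On the right side, $\chi f(\xi)-f(\infty)$ is exponentially small near $p_e$, and the rest of $\Gamma_e$ has negligible $\nu$-measure by Lemma~\ref{lem:K}. This proves \eqref{identity}. The same argument shows that
\begin{equation}\label{annulus}
\int_{\mathcal N\setminus\mathcal N'}G(\xi)\,d\mu=o(k_{ij})\quad\text{for every neighborhood $\mathcal N'$ of $z$.}
\end{equation}

\smallskip
\emph{Step 6. Two test functions.} In $\mathcal N$ we have
\begin{equation}\label{Lf}
L[f(\xi)]=\lambda(\alpha_*+r_1)f''+\lambda\big((1+r_2)\xi+O(\sqrt\ep)\big)f',
\end{equation}
where $|r_1|+|r_2|\le C|x-z|+o(1)$. We may decrease $\kappa_1$, and we assume that $\kappa_1\alpha_*<1/2$. Define $f_0$ by $f_0(-\infty)=0$ and
\[
f_0'(\xi):=\begin{cases}\exp(\xi-11\xi^2/16\alpha_*)&\text{if }\xi\le0,\\ \exp(\xi-\kappa_1\xi^2/2)&\text{if }\xi\ge0 .\end{cases}
\]
It is $C^2$ and satisfies \eqref{adm}. By \eqref{Lf}, $L[f_0(\xi)]\ge\kappa f_0'(\xi)$ if $\mathcal N$ is small. So \eqref{identity} yields
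\begin{equation}\label{tight}
\int_{\mathcal N}f_0'(\xi)\,d\mu\le Ck_{ij}.
\end{equation}

Next let $f_1:=\Psi w_0-w$, where $w_0$ has variance $\alpha_*$. By Lemma~\ref{lem:prof} it satisfies \eqref{adm} and, for small $\kappa_1$, $|L[f_1(\xi)]|\le CG(\xi)$. Moreover $f_1(\infty)=\Psi-1$ and, by \eqref{profile},
\[
\lambda(\alpha_*f_1''+\xi f_1')=\lambda\big(\alpha(c_*+d_*w)-\alpha_*\big)w'' .
\]
By Proposition~\ref{prop:layer}(i), the right side is the limit of $E/d_j$ as $x\to z$ with $\xi$ bounded. Thus $Q:=E/d_j-L[f_1(\xi)]$ tends to $0$ in this regime. By Proposition~\ref{prop:layer}(ii), $|Q|\le CG(\xi)$ in $\mathcal N$.

Since $G/f_0'\to0$ as $|\xi|\to\infty$, for each $\eta>0$ there is a neighborhood $\mathcal N'$ of $z$ in which $|Q|\le\eta f_0'(\xi)$ for all small $\ep$. By \eqref{annulus} and \eqref{tight}, $\int_{\mathcal N}|Q|\,d\mu=o(k_{ij})$. Now \eqref{identity} for $f_1$ gives \eqref{goal3}, and the proof is complete.\qed

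\section{The proof of Theorem~\ref{thm:ode}}\label{sec:ode}

By symmetry we prove only the upper bound. We add to $\bc$ an exponentially small corrector which turns it into a strict subsolution of \eqref{ode}. Let $P=P(t)$ be the matrix with zero diagonal and $P_{ij}:=\e^{-\tilde V_{ij}(c_i(t))/\ep}$. Set
\[
T:=\e^{v_0/2\ep},\qquad p_i:=\sum_jP_{ij}|c_j-c_i|,\qquad S:=\sum_{k\ge0}(TP)^k,\qquad S_N:=\sum_{k<N}(TP)^k .
\]
The matrix $TP$ is exponentially small.

\smallskip
\emph{Step 1. Indirect transitions are dominated by chains.} We claim that, for some $\eta>0$,
\begin{equation}\label{chain}
\e^{-W_{ij}(c_i)/\ep}|c_j-c_i|\le\e^{-2\eta/\ep}(Sp)_i .
\end{equation}
Cut a curve $\gamma$ from $x_i$ to $x_j$ whenever it enters a set $\overline O_l$ other than the one it last visited. This gives a chain $i=i_0,\dots,i_m=j$. By the choice of the $O_l$,
\[
\sum_{k=1}^m\tilde V_{i_{k-1}i_k}(c_i)\le S^{c_i}(\gamma)+(m-1)v_0/4 .
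\]
Each term on the left is at least $v_0$, so $m$ is bounded if the action is.

If $W_{ij}(c_i)$ is attained in a third set $\overline O_l$, we take $\gamma$ almost optimal for $W_{ij}(c_i)$, and then $m\ge2$. If it is attained in $\cE_2$, we take $\gamma$ almost optimal for $V_{ij}(c_i)$, and use that \eqref{H} holds uniformly on $I$. In both cases, for a fixed $\eta>0$,
\[
T^{m-1}\prod_{k=1}^m\e^{-\tilde V_{i_{k-1}i_k}(c_i)/\ep}\ge\e^{(3\eta-W_{ij}(c_i))/\ep}.
\]
Let $k$ be the first index with $|c_{i_k}-c_{i_{k-1}}|\ge\ep|c_j-c_i|$. The levels $c_{i_0},\dots,c_{i_{k-1}}$ are within $C\ep$ of $c_i$. So the first $k$ factors of the product are comparable to the corresponding entries of $P$. Each later factor is at most $1/T$. Since
\[
(Sp)_i\ge T^{k-1}P_{i_0i_1}\cdots P_{i_{k-1}i_k}\,\ep|c_j-c_i|,
\]
we obtain \eqref{chain}.

\smallskip
\emph{Step 2. The corrector.} Fix $0<\gamma<\eta/(2N+1)$ and put
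\[
A^+:=\e^{-\gamma/\ep}P-T^{-1}\mathrm{Id},\quad A^-:=\e^{\gamma/\ep}P,\quad q^+:=\e^{-\gamma/\ep}p,\quad q^-:=\e^{-\eta/\ep}Sp .
\]
Let $U^\pm(t,s)$ be the fundamental matrices of $A^\pm$. Their entries are nonnegative. Define
\[
y^\pm(t):=\int_{\max\{t_0,\,t-T\}}^tU^\pm(t,s)\,q^\pm(s)\,ds .
\]
These vectors are nonnegative and $O(\e^{-v_0/2\ep})$.

By Proposition~\ref{prop:const}, $|\dot\bc|\preceq\e^{-v_0/\ep}$. So the entries of $P$ change by at most a factor $2$ in time $T$. We also use that $\sum_{k\ge0}B^k\le2\sum_{k<N}B^k$, entrywise, for every small nonnegative $N\times N$ matrix $B$. This holds because a walk with $N$ steps contains a loop, whence $B^N\le C\|B\|\sum_{k<N}B^k$. With $P$, $S$ and $S_N$ taken at time $s=t-T$, we get
\begin{align*}
U^+(t,s)&\ge\e^{-1}\exp\big(\tfrac12\e^{-\gamma/\ep}TP\big)\ge\kappa\,\e^{-N\gamma/\ep}S_N,\\
U^-(t,s)S&\le\sum_{k\ge0}\big(4\e^{\gamma/\ep}TP\big)^k\le C\e^{N\gamma/\ep}S_N .
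\end{align*}
Hence $U^+(t,s)q^+(s)\ge U^-(t,s)q^-(s)$, and therefore, for all $t\ge t_0$,
\begin{equation}\label{corr}
\dot y^+-\dot y^-\le A^+y^+-A^-y^-+q^+-q^- .
\end{equation}

\smallskip
\emph{Step 3. Comparison.} Let $\tilde\bc:=\bc+y^+-y^-$, $h(r):=r+\delta|r|$ and
\[
\omega_{ij}:=\sum_{j(e)=j}k_{ie}(\tilde c_i)\Psi_e(\tilde c_i,\tilde c_j).
\]
By Lemma~\ref{lem:lin}, $P_{ij}\preceq\omega_{ij}\preceq P_{ij}$. We use \eqref{strong} with $c=\tilde c_i$ and with a tolerance much smaller than $\delta$ and $\eta$. Together with \eqref{chain} and the continuity of $\Psi_e$, it gives
\[
\dot c_i<\sum_j\omega_{ij}h(c_j-c_i)-q_i^++q_i^-+\e^{-(M-\delta)/\ep}.
\]
The slopes of $h$ lie in $[1-\delta,2]$, and $2\sum_j\omega_{ij}\le1/T$. Thus
\[
\sum_j\omega_{ij}h(\tilde c_j-\tilde c_i)\ge\sum_j\omega_{ij}h(c_j-c_i)+(A^+y^+-A^-y^-)_i .
\]
Adding \eqref{corr}, we arrive at
\[
\frac{d\tilde c_i}{dt}<\sum_eh(F_{ie}(\tilde\bc))+\e^{-(M-\delta)/\ep}.
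\]

We have $\tilde\bc(t_0)<\bc^+(t_0)$. By Lemma~\ref{lem:prof}, $F_{ie}$ is nondecreasing in $c_{j(e)}$. So the last inequality excludes a first time at which $\tilde c_i=c_i^+$ for some $i$. Hence $\tilde\bc<\bc^+$ on $[t_0,t_1]$. Since $u(x_i,\cdot)-\tilde c_i$ is exponentially small, the theorem follows.\qed

\section{The proofs of Theorem~\ref{thm:univ} and Corollary~\ref{cor}}\label{sec:univ}

\subsection*{The network}
Let $n_0\ge\max\{1,\deg f\}$. The $n_0$-th powers of the affine functions in a nonempty open set span the polynomials of degree at most $n_0$. Indeed, a linear functional which annihilates them annihilates all such powers, by analyticity, and is then zero by polarization.

We may therefore choose affine functions $\ell_1,\dots,\ell_m$, with values in $(1,2)$ on $\mathcal B$, and vectors $v_k\in\R^d$, such that
\[
f(p)+p=\sum_{k=1}^m\ell_k(p)^{n_0}v_k ,
\]
and such that $\ell(p)=\ell(0)+Bp$ has an injective linear part $B$. Consider in $\R^m$ the system
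\begin{equation}\label{q}
\dot q=\ell(0)-q+B\sum_kq_k^{n_0}v_k .
\end{equation}
If we write $q=\ell(p)+q^\perp$, with $q^\perp$ orthogonal to the range of $B$, it becomes
\begin{equation}\label{pq}
\dot q^\perp=-q^\perp,\qquad\dot p=f(p)+O(|q^\perp|).
\end{equation}
In the variables $c_l=q_l^{n_0}\in[1,2^{n_0}]$, \eqref{q} has the form
\[
\dot c_l=\phi_l(c_l)+\sum_{k\ne l}\psi_{lk}(c_l)\,c_k ,
\]
with smooth $\phi_l$ and $\psi_{lk}$.

Now put $c_{m+1}:=R:=2^{n_0}+1$ and $c_{-k}:=-c_k$. We claim that this system can be written as
\begin{equation}\label{net}
\dot c_l=\sum_{k\ne\pm l}K_{lk}(c_l)(c_k-c_l),\qquad1\le l\le m,
\end{equation}
where $k\in\{\pm1,\dots,\pm(m+1)\}$ and the $K_{lk}\ge1$ are smooth. Indeed, let $K_{lk}$ be one large constant for all $k<0$, and let $K_{lk}:=K_{l,-k}+\psi_{lk}$ for $1\le k\le m$. The remaining terms depend only on $c_l$. Since $R-c_l\ge1$, they determine $K_{l,m+1}(c_l)$, which is at least $1$ if the constant is large. We extend the $K_{lk}$ to bounded smooth functions from $\R$ to $[1,\infty)$.

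\subsection*{The equation}
Choose $x_1,\dots,x_{m+1}\in\R^3$ in general position and put $x_{-l}:=-x_l$. Then the edges $[x_l,x_k]$, $k\ne\pm l$, meet only at their ends. After a dilation, the balls $B_2(x_l)$ are disjoint, and each meets only the edges ending at its center.

For an edge of length $2h$, let $s$ be the coordinate along it and $x'$ the orthogonal coordinate. For small $\rho>0$ the cylinders $\{1\le s\le2h-1,\ |x'|<3\rho\}$ are disjoint. Put $\lambda_0:=1/2+\rho^2$. For each edge choose a smooth $\varphi$ on $[0,2h]$, symmetric about $h$, with
\[
\varphi(s)=s^2/2\ \text{ on }[0,1],\quad\varphi'>0\ \text{ on }(0,h),\quad\varphi(h)=\lambda_0,\quad\varphi''(h)=-1 .
\]
Let $U:=\varphi(s)+|x'|^2/2$ on the cylinders, and $U:=|x-x_l|^2/2$ on the rest of the ball of radius $(1+9\rho^2)^{1/2}$ about $x_l$. All choices are made symmetric under $x\mapsto-x$.

The function $U$ is smooth, and the domain $\{U<\lambda_0+\rho^2\}$ is relatively compact in the union of the balls and cylinders. We extend $U$ smoothly from a neighborhood of its closure. In the balls about $x_{\pm(m+1)}$ we push the boundary inward, within a narrow cone away from the cylinders. We do this so that it remains a smooth radial graph, with a unique point nearest to the center, at distance $1/2$. The resulting domain is $\gO'$. The drift $b=-DU$ satisfies \eqref{A} there. Its wells are the $x_l$, and its saddles are the midpoints of the edges.

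For $1\le l\le m$ write $x-x_l=r\omega$ with $|\omega|=1$. Choose a bounded smooth $\gamma_l(\omega,c)\ge0$ which, for each $k$, equals $\log K_{lk}(c)$ near the closed set of directions subtended by the cylinder of $[x_l,x_k]$. Choose a smooth $\vartheta\ge0$, supported in $(1/4,1/2)$, with $2\int\vartheta(r)\,dr/r=1$. Set
\[
a(x,c):=\mathrm{Id}+\vartheta(r)\gamma_l(\omega,c)(\mathrm{Id}-\omega\otimes\omega)\quad\text{in }B_{1/2}(x_l).
\]
Define $a$ in the opposite balls by $a(-x,-c)=a(x,c)$, and let $a=\mathrm{Id}$ elsewhere. Then $aDU=DU$. Hence, for a curve $\gamma$ from $x$ to $y$,
\begin{equation}\label{action}
S^c(\gamma)=U(y)-U(x)+\frac14\int a^{-1}(\dot\gamma-DU)\cdot(\dot\gamma-DU)\,dt .
\end{equation}

Put $\Xi_l:=\ell_l^{n_0}$. Let $g$ be smooth and odd, equal to $\Xi_l(p_0)$ in $B_{1/2}(x_l)$ for $1\le l\le m$, and equal to $R$ near $\overline B_1(x_{m+1})$. By prescribing its first two normal derivatives, we arrange that $b\cdot Dg=\tr[a(x,g)D^2g]=0$ on $\pl\gO'$. The Dirichlet problem then has a unique classical solution $u=u^\ep$ \cite[Chapters V and VI]{LSU}, which depends continuously on $\ep$. It is bounded by $C_0:=\max|g|$, and it is odd by uniqueness.

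We record two facts:
\begin{equation}\label{pin}
\begin{gathered}
\sup_{t\le\ep^{-3}}|u(x_l,t)-\Xi_l(p_0)|\to0\quad\text{for }1\le l\le m,\\
\sup_{t\ge\ep^{-3}}|u(x_{m+1},t)-R|\to0 .
\end{gathered}
\end{equation}
For the first, compare $\pm(u-\Xi_l(p_0))$ in $B_{1/4}(x_l)$ with the supersolution $2C_0\exp((r^2-1/16)/4\ep)+t\,\e^{-\kappa/\ep}$.

For the second, choose a smooth radial subdomain of $\gO'\cap B_1(x_{m+1})$ whose boundary has the same unique nearest point as $\pl\gO'$, and agrees with $\pl\gO'$ near that point. There the equation is linear, with one well and quasi-potential $|x-x_{m+1}|^2/2$. We bound $u$ from above and below by solutions with continuous time-independent data, equal to $R$ at the center and at the nearest point. By \cite[Theorem 1(ii)]{IS1}, if such data take the same value at the well and at all boundary minima of the quasi-potential, then the solution tends to this value, locally uniformly in space and uniformly for $t\ge\ep^{-3}$. This gives \eqref{pin}.

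\subsection*{The rates}
Let $\gO$ be an inner parallel domain of $\gO'$, so close to it that \eqref{A} holds and $U>\lambda_0+3\rho^2/4$ on $\pl\gO$ outside the two modified balls. Since $a=\mathrm{Id}$ at the saddles, all $\Psi_e$ equal $1$. We need the values of the linear rates, so we repeat Step~3 of Section~\ref{sec:law} with an explicit measure. It is built from the usual test function of potential theory \cite{BEGK}.

\begin{lem}\label{lem:rates}
For a suitable $1\le\tau\preceq1$, the averages $c_k(t)$ satisfy, uniformly for $t\ge\ep^{-3}$ and $1\le l\le m$,
\[
2\pi\e^{\lambda_0/\ep}\,\dot c_l=\sum_{k\ne\pm l}K_{lk}(c_l)(c_k-c_l)+o(1).
\]
\end{lem}

\begin{proof}
Fix $l$ and $t$, and freeze $a$ at $c=c_l(t)$. In this proof a term is negligible if it is $O(\e^{-(\lambda_0+\kappa)/\ep})$.

We have $U\ge\lambda_0$ on $\pl A_l$. So \eqref{action} and Proposition~\ref{prop:const} give
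\begin{equation}\label{in}
|u-c|\preceq\e^{-(\lambda_0-U)/\ep}\quad\text{in }A_l\times[t-1,t+\tau].
\end{equation}
Let $Y$ be the set of points in the ball about $x_l$ with $r\ge1/4$, $U\le\lambda_0+\rho^2/2$ and $D_\omega\gamma_l\ne0$. From $x\in Y$, the solution of $\dot\gamma=DU(\gamma)$ is radial. It reaches the level $\lambda_0+2\rho^2/3$ in bounded time, within a compact subset of $A_l$. Consider a curve from $x$ up to its first exit from $A_l$. By Gronwall's inequality, either the integral in \eqref{action} is at least $\kappa$, or the curve follows this solution up to the level $\lambda_0+\rho^2/2$. So its action is at least $\lambda_0-U(x)+\kappa$, and \eqref{in} improves on $Y$ by an exponentially small factor.

Let $A:=\exp(2\gamma_l(\omega,c)\int_0^r\vartheta(r')\,dr'/r')$. It equals $1$ near $x_l$ and $K_{lk}(c)$ on the cylinder of $[x_l,x_k]$. Since $\dv(\mathrm{Id}-\omega\otimes\omega)=-2\omega/r$, we have $\dv(Aa)=0$ wherever $r<1/4$ or $D_\omega\gamma_l=0$.

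On each cylinder at $x_l$, with $s$ measured from $x_l$, choose a cutoff $\chi(s)$ with small support, equal to $1$ near $h$. Put
\[
\zeta:=Z^{-1}\int_s^{2h}\chi\,\e^{\varphi/\ep},\qquad Z:=\int\chi\,\e^{\varphi/\ep}=(1+o(1))\sqrt{2\pi\ep}\,\e^{\lambda_0/\ep}.
\]
Let $\zeta:=1$ on the rest of the ball about $x_l$, and $\zeta:=0$ elsewhere. Let $\Pi$ be $A\zeta\e^{-U/\ep}$ times a cutoff which is $1$ for $U\le\lambda_0+\rho^2/2$ and $0$ for $U\ge\lambda_0+2\rho^2/3$. Then $\Pi\in C_c^\infty(\gO)$, $\Pi\preceq\e^{-\lambda_0/\ep}$ outside $A_l$, and $\int\Pi=(1+o(1))(2\pi\ep)^{3/2}$.

Where $U\ge\lambda_0+\rho^2/2$, the adjoint expression $(L^c)^*\Pi$ is negligible. Elsewhere $aDU=DU$ gives
\[
(L^c)^*\Pi=\ep\dv\Big(\e^{-U/\ep}\big(\zeta\dv(Aa)+AaD\zeta\big)\Big).
\]
The first term is supported in $\overline Y$, so its integral against $u-c$ is negligible. On the cylinder of $[x_l,x_k]$ the second term is
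\[
-\ep K_{lk}(c)Z^{-1}\chi'(s)\,\e^{-|x'|^2/2\ep}.
\]
The support of $\chi'$ has one part in $A_l$, where $\int\chi'=1$ and $u-c=o(1)$. The other part is in $A_k$, where $\int\chi'=-1$ and $u-c_k=o(1)$.

Finally, on the support of $\Pi$, $u_t-L^cu$ vanishes outside $B_{1/2}(x_l)$. In this ball $\ep D^2u$ is exponentially small, so the integral of $\Pi(u_t-L^cu)$ is negligible by \eqref{in}. Altogether, on $[t,t+\tau]$,
\[
\frac{\int\Pi\,u_t}{\int\Pi}=\frac{\ep\cdot2\pi\ep}{(2\pi\ep)^2}\,\e^{-\lambda_0/\ep}\Big(\sum_kK_{lk}(c)(c_k-c)+o(1)\Big).
\]
Proposition~\ref{prop:const} with $\tau=0$ gives $|\int\Pi u/\int\Pi-u(x_l,\cdot)|\le\tau_0\e^{-\lambda_0/\ep}$, with $1\le\tau_0\preceq1$ independent of $\tau$. We take $\tau:=\tau_0/\ep$ and average over $[t,t+\tau]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
We use the time $s=(t-\ep^{-3})/(2\pi\e^{\lambda_0/\ep})$. By oddness and \eqref{pin}, $c_{-k}=-c_k$ and $c_{m+1}=R+o(1)$. By Lemma~\ref{lem:rates}, $(c_1,\dots,c_m)$ solves \eqref{net} up to a uniform error $o(1)$. By \eqref{pin} and Proposition~\ref{prop:const}, it starts at $\Xi(p_0)+o(1)$.

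As long as all $c_l$ lie in $[1,2^{n_0}]$, the corresponding $(p,q^\perp)$ solves \eqref{pq} up to $o(1)$. So $q^\perp=o(1)$ and $\dot p=f(p)+o(1)$, uniformly in $s$. Since $f$ points strictly inward, $p$ cannot leave $\mathcal B$. Since $\ell(\mathcal B)\subset(1,2)^m$, the $c_l$ never reach the ends of their interval.

We take $p^\ep:=p$. By Proposition~\ref{prop:const}, $u(x_l,t)-c_l(t)\to0$ uniformly for $t\ge\ep^{-3}$. Earlier times are covered by \eqref{pin}, and the shift in $s$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In $\R^2=\mathbb C$ take $f(p)=(1-|p|^2+\mathrm i)p$, $\mathcal B=\overline B_2(0)$ and $p_0=1$. Then $|p^\ep|\to1$ and $(\arg p^\ep)'\to1$, uniformly on $[0,\infty)$. This proves the second claim.

Apply to $(u^\ep(x_l,t))_{l=1}^m$ a continuous left inverse of $\Xi$, defined near $\Xi(\mathcal B)$. We obtain a point $\hat p(\ep,t)$, continuous in $(\ep,t)$, with $\hat p(\ep,0)=1$ and $|\hat p|\to1$ uniformly. Its continuous argument vanishing at $t=0$ equals $(1+o(1))\,t/(2\pi\e^{\lambda_0/\ep})+o(1)$.

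At $t=\exp(\lambda/\ep)$, with $\lambda>\lambda_0$, this argument is continuous in $\ep$ and tends to infinity. So it takes every value modulo $2\pi$ along some sequence $\ep\to0$. The set of limit points is therefore $\Xi(\{|p|=1\})$.
\end{proof}

\appendix
\section{The profile equation}\label{app}

Equation \eqref{profile} describes the similarity solutions of a nonlinear heat equation, whose existence and uniqueness are classical; see \cite{DP}. We include a short proof, together with the tail estimates used above.

\begin{lem}\label{lem:prof}
Let $\alpha$ be smooth and positive. For $(c,c')\in I^2$, \eqref{profile} has a unique solution $w$. It depends continuously on $(c,c')$ in the uniform norm, and $0<w'\le C\e^{-\kappa\xi^2}$. The limit $\Psi$ in \eqref{Psi} is positive and continuous, $\Psi(c,c)=1$, and $\Psi(c,c')(c'-c)$ is nondecreasing in $c'$. For $\xi\le0$ we have $w\le Cw_0$, and $f_1:=\Psi w_0-w$ satisfies
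\[
|f_1|+|f_1'|+|f_1''|\le C(1+|\xi|)\,\e^{-\xi^2/\alpha(c)}.
\]
\end{lem}

\begin{proof}
Let $d=c'-c$. The solutions are the fixed points of the map which sends a continuous $v:[-\infty,\infty]\to[0,1]$ to the distribution function with density proportional to
\[
\exp\Big(-\int_0^\xi\frac{s\,ds}{\alpha(c+dv(s))}\Big).
\]
These densities lie between two fixed multiples of Gaussians. Schauder's fixed point theorem therefore gives a solution, with the stated bound on $w'$.

Next,
\[
\Big(\log\frac{w'}{w_0'}\Big)'=\xi\Big(\frac1{\alpha(c)}-\frac1{\alpha(c+dw)}\Big)=O(|\xi|w),
\]
which is integrable at $-\infty$. So $\Psi$ exists and lies between positive constants, and $w\le Cw_0$ for $\xi\le0$. Inserting this bound, we get $w'=\Psi w_0'\,(1+O(\e^{-\xi^2/2\alpha(c)}))$. This and the equations for $w$ and $w_0$ give the estimate of $f_1$.

Let $w_1$ and $w_2$ be solutions for $(c,c_1')$ and $(c,c_2')$, where $c_1'\le c_2'$. Put $U_k:=c+(c_k'-c)w_k$. With $A'=1/\alpha$, we have $U_k''+\xi A(U_k)'=0$. Suppose that $U_1>U_2$ on a maximal interval $(\xi_1,\xi_2)$. Then $U_1-U_2$ vanishes at both ends, at a Gaussian rate if an end is infinite. An integration by parts gives
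\[
0\ge\big[U_1'-U_2'\big]_{\xi_1}^{\xi_2}=\int_{\xi_1}^{\xi_2}\big(A(U_1)-A(U_2)\big)\,d\xi>0,
\]
a contradiction. Thus $U_1\le U_2$.

This proves uniqueness for $d\ne0$. For $d=0$ the equation is linear, and $w=w_0$. It also proves the monotonicity, because $\Psi(c,c_k')(c_k'-c)$ is the limit of $(U_k-c)/w_0$ at $-\infty$. The continuity of $w$ and $\Psi$ follows from compactness, uniqueness and dominated convergence.
\end{proof}

To see that $\Psi$ is not trivial, let $\alpha=1+\eta\beta$ with $\beta(c)=0$. The formula for $w'/w_0'$ and the condition $\int w'=1$ give
\[
\Psi(c,c')=1-\eta\int_\R\xi\,(1-w_0)\,\beta\big(c+(c'-c)w_0\big)\,d\xi+o(\eta).
\]
The integral is positive for $\beta(r)=(r-c)^2$ and $c'\ne c$.

\end{document}
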